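# Symmetry and uniqueness of minimizing monopoles in the SU(2) Yang–Mills–Higgs model at small and large coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the SU(2) Yang–Mills–Higgs energy on $\mathbb R^3$, with Higgs self-coupling $\lambda>0$, over all configurations of non-zero magnetic charge. For all small enough and all large enough $\lambda$ we prove that there are exactly two minimizers up to translations and gauge transformations. They are the spherically symmetric 't Hooft–Polyakov monopole and its charge conjugate. For every $\lambda>0$ we show that minimizers exist and have charge $\pm1$.

## 1. Introduction

The monopole of 't Hooft [tH] and Polyakov [Po] comes from a spherically symmetric ansatz. It is generally taken to be the lightest magnetically charged configuration of the SU(2) Yang–Mills–Higgs model. This is known when the Higgs self-coupling vanishes, because minimizers then solve a first order system. For positive coupling no such reduction exists. As far as we know, it has been open for every positive coupling whether a configuration without symmetry can have lower energy. Here we settle the question for small and for large coupling.

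We identify $\mathfrak{su}(2)$ with $(\mathbb R^3,\times)$. A configuration is a pair $c=(A,\Phi)$ with $A_1,A_2,A_3,\Phi:\mathbb R^3\to\mathbb R^3$. Summing over repeated indices, we set
$$D_i=\partial_i+A_i\times,\qquad F_{il}=\partial_iA_l-\partial_lA_i+A_i\times A_l,\qquad B_i=-\tfrac12\epsilon_{ilm}F_{lm},\qquad \rho=|\Phi|.$$
The energy is
$$E_\lambda[c]=\int_{\mathbb R^3}\big[|B|^2+|D\Phi|^2+V\big]dx,\qquad V=\frac\lambda4(1-\rho^2)^2, \tag{1.1}$$
on the class $\mathcal C=\{c\in H^1_{loc}: B,\ D\Phi,\ 1-\rho^2\in L^2\}$. Its critical points solve
$$\operatorname{curl}_AB=\Phi\times D\Phi,\qquad D_iD_i\Phi=-\theta\Phi,\qquad\text{where }\theta=\frac\lambda2(1-\rho^2). \tag{1.2}$$
Every configuration satisfies
$$\operatorname{div}_AB=0,\qquad \operatorname{curl}_AD\Phi=\Phi\times B. \tag{1.3}$$
The magnetic charge $k[c]=\frac1{4\pi}\int B_i\cdot D_i\Phi$ is an integer [Gr], and Bogomol'nyi's identity [Bo] reads
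$$E_0[c]=\pm8\pi k[c]+\|B\mp D\Phi\|_2^2. \tag{1.4}$$
By a *minimizer* we mean a solution of the problem
$$\mathcal E_\lambda=\inf\{E_\lambda[c]: c\in\mathcal C,\ k[c]\ne0\}. \tag{1.5}$$

**Two group actions on $\mathcal C$.** The following transformations preserve (1.5).

- **Charge conjugation.** The map $(A,\Phi)\mapsto(A,-\Phi)$ reverses the sign of $k$.
- **Rigid motions and gauge transformations.** Translations, rotations and maps $G\in H^2_{loc}(\mathbb R^3,SO(3))$ act in the usual way and preserve $k$.

**Definition 1.1.** A smooth configuration is *spherically symmetric* if for every rotation field $X=z\times x$, $z\in\mathbb R^3$, there is a smooth $\gamma_z:\mathbb R^3\to\mathbb R^3$ with $\mathrm{Lie}_XA=D\gamma_z$ and $\mathrm{Lie}_X\Phi=\Phi\times\gamma_z$.

Write $r=|x|$ and $\hat x=x/r$. The next statement is proved in Section 2.

**Proposition 1.2.** *Let $c$ be a spherically symmetric solution of (1.2) with $\Phi(0)=0$ and $D\Phi(0)$ invertible. Then, in a suitable gauge, $c$ has the 't Hooft–Polyakov form*
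$$\Phi=H(r)\hat x,\qquad A_i=(K(r)-1)\,\hat x\times\partial_i\hat x,\qquad K(0)=1. \tag{1.6}$$

The closest earlier results are the following.

- For $\lambda=0$, the charge-one minimizer is unique [Hi, Do]. It is the explicit solution of Prasad and Sommerfield [PS].
- For $\lambda>0$, solutions of the form (1.6) were found by minimizing within that class [TFS, SW], and further solutions by min-max [ST]. See the survey in [CFL, §1.2]. The second variation at the symmetric solution enters Badran's recent construction [Ba]. None of this compares the monopole with arbitrary competitors.
- Without gauge field, symmetry of Ginzburg–Landau minimizers was proved in [Mi, MP] for entire solutions and recently in [CLWY, IN] for balls. For the planar abelian model at large coupling, see [PaR].

Our main result is the following.

**Theorem 1.3.** *There exist $0<\lambda_0<\lambda_1<\infty$ such that, for every $\lambda\in(0,\lambda_0)\cup(\lambda_1,\infty)$, problem (1.5) has exactly two minimizers $c_\lambda^\pm=(A_\lambda,\pm\Phi_\lambda)$ up to translations and gauge transformations. They have charge $\pm1$ and are of the form (1.6), with $K>0$ and $\pm H>0$ on $(0,\infty)$.*

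In particular, $c_\lambda^+$ is the unique minimizer of charge one. The thresholds come from compactness arguments and are not explicit. We do not prove symmetry for $\lambda\in[\lambda_0,\lambda_1]$.

The strategy is taken from the work of Ignat, Nguyen, Slastikov and Zarnescu [INSZ] on Landau–de Gennes minimizers in large disks. They show that all minimizers approach a nondegenerate minimizer of a limit problem. Near this limit there is room for only one solution, in a parameter-dependent norm which treats the direction normal to the vacuum manifold as stiff. Symmetry is then forced. Section 4.1 explains how we adapt this idea.

Our second result holds for all couplings.

**Theorem 1.4.** *For every $\lambda>0$ the infimum (1.5) is attained, $8\pi\le\mathcal E_\lambda<16\pi$, and every minimizer has charge $\pm1$.*

Table 1 lists the limit objects that occur in the proof of Theorem 1.3.

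**Table 1.** Limits of minimizers and the zero modes they contribute.

| Regime | Scale | Limit | Zero modes |
|---|---|---|---|
| $\lambda\to0$ | $r\sim1$ | Prasad–Sommerfield monopole | 3 translations, 1 gauge mode |
| $\lambda\to\infty$ | $r\sim1$ | monopole with $\rho\equiv1$ | 1 gauge mode |
| $\lambda\to\infty$ | $\lambda^{-1/2}\ll r\ll1$ | harmonic map $\hat x$ | none |
| $\lambda\to\infty$ | $r\sim\lambda^{-1/2}$ | Ginzburg–Landau hedgehog | 3 translations |

Section 2 treats symmetric configurations. Section 3 proves Theorem 1.4, and Section 4 proves Theorem 1.3. Two technical lemmas are placed in Appendices A and B. We write $\mathbb B_r$ and $\mathbb S_r$ for balls and spheres. Constants $C$ are independent of $\lambda$ unless $\lambda$ is fixed.

## 2. Structure of symmetric configurations. Proof of Proposition 1.2

For a configuration of the form (1.6),
$$E_\lambda=4\pi\int_0^\infty\Big[2K'^2+\frac{(1-K^2)^2}{r^2}+r^2H'^2+2K^2H^2+\frac\lambda4r^2(1-H^2)^2\Big]dr. \tag{2.1}$$
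If this is finite, with $\lambda>0$, then $c\in\mathcal C$ and $k[c]=H(\infty)=\pm1$.

*Proof of Proposition 1.2.* Parallel transport along rays gives a smooth gauge with $x_iA_i=0$. The form $\mathrm{Lie}_XA$ then has no radial component. Hence $\partial_r\gamma_z=0$, and $\gamma_z$ is constant.

Let $M=\nabla\Phi(0)$. Differentiating $\mathrm{Lie}_X\Phi=\Phi\times\gamma_z$ at the origin gives $M(z\times x)=Mx\times\gamma_z$. So conjugation by $M$ preserves antisymmetric matrices, and $M^TM$ commutes with all of them. Thus $M$ is a multiple of a rotation. After a constant gauge transformation it is a multiple of the identity, and then $\gamma_z=-z$.

The configuration is now invariant under simultaneous rotations of domain and target. Therefore
$$\Phi=H\hat x,\qquad A_i=(K-1)\hat x\times\partial_i\hat x+\tilde K\,\partial_i\hat x,$$
where $K-1,\tilde K=O(r^2)$ and $K',\tilde K'=O(r)$ at the origin. The energy density is that of (2.1), with $K^2+\tilde K^2$ and $K'^2+\tilde K'^2$ in place of $K^2$ and $K'^2$. Hence $K$ and $\tilde K$ solve the same linear equation
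$$y''=\big(H^2-(1-K^2-\tilde K^2)r^{-2}\big)y.$$
Their Wronskian is constant and vanishes at $0$. Since $K(0)=1$ and $\tilde K(0)=0$, we get $\tilde K\equiv0$. ∎

**Lemma 2.1.** *If a minimizer has the form (1.6), then $K>0$ and $H$ has no zero in $(0,\infty)$. For $\lambda>4$ there is at most one such minimizer with $H>0$.*

*Proof.* The pair $(|K|,|H|)$ also minimizes, so it is a $C^2$ solution of the Euler–Lagrange equations of (2.1). A zero of $K$ or $H$ would be a double zero, and that function would vanish identically. This is impossible.

In the variables $K^2$ and $H^2$ the gradient terms of (2.1) are convex. The Hessian of the remaining terms has positive diagonal and determinant $\lambda-4$. This gives uniqueness for $\lambda>4$. ∎

## 3. Existence of minimizers. Proof of Theorem 1.4

We use two standard results.

**(R1)** ([U], [We, Theorem A′]) Let $p\in\{2,6\}$. A sequence of $W^{1,p}_{loc}$ connections on $\mathbb R^3$ with curvature bounded in $L^p$ has a subsequence which converges weakly in $W^{1,p}_{loc}$ after gauge transformations. By approximation, these transformations may be taken smooth.

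**(R2)** ([JT, §IV.10 and Chapter V]) For $\lambda>0$, a weak solution of (1.2) in $\mathcal C$ is smooth in a suitable gauge and satisfies $\rho\le1$. Moreover $1-\rho$, $|D\Phi|$ and $|\Phi\times B|$ decay exponentially.

Kato's inequality $|\nabla|Y||\le|DY|$ gives covariant Sobolev and Hardy inequalities. In particular, $\|1-\rho\|_6\le C\|D\Phi\|_2$ on $\mathcal C$.

**Lemma 3.1.** *If $\|B\|_2^2\le16\pi$ and $Y=(Y_1,Y_2,Y_3)\in L^2\cap H^1_{loc}$, then*
$$\|DY\|_2+\|Y\|_6\le C\big(\|\operatorname{curl}_AY\|_2+\|\operatorname{div}_AY\|_2+\|Y\|_2\big).$$

*Proof.* By a cutoff we may assume that $Y$ has compact support. Integration by parts gives
$$\|DY\|_2^2\le\|\operatorname{curl}_AY\|_2^2+\|\operatorname{div}_AY\|_2^2+C\int|B||Y|^2.$$
The last integral is at most $C\|Y\|_4^2\le C\|Y\|_2^{1/2}\|DY\|_2^{3/2}$, which can be absorbed. ∎

By (1.2) and (1.3), a solution with $E_\lambda\le16\pi$ therefore satisfies
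$$\|DB\|_2+\|B\|_6\le C,\qquad\text{and also}\quad\|D\Phi\|_6\le C\ \text{ if }\lambda\le1. \tag{3.1}$$

Where $\Phi\ne0$, put
$$n=\Phi/\rho,\qquad W_i=D_in,\qquad b_i=n\cdot B_i,\qquad \omega_i=\tfrac12\epsilon_{ilm}\,n\cdot(W_l\times W_m).$$
Expanding the products gives $b+\omega=\omega^0-\operatorname{curl}(n\cdot A)$, where $\omega^0$ is $\omega$ computed with $A=0$. So, for almost every sphere in a region where $n$ is continuous,
$$\int_{\mathbb S_r}(b+\omega)\cdot\hat x=4\pi\deg(n|_{\mathbb S_r}). \tag{3.2}$$

**Lemma 3.2.** *Let $c\in H^1_{loc}$ with $E_0[c]<\infty$ and $1-\rho\in L^6$. Suppose that outside a ball $\Phi$ is continuous and $\rho\ge\frac12$. Then $k[c]$ is the degree of $n$ on large spheres.*

*Proof.* By (1.3), $\int_{\mathbb B_r}B_i\cdot D_i\Phi$ is the flux of $\rho b$ through $\mathbb S_r$. By (3.2), this flux differs from $4\pi\deg n$ by the flux of $(\rho-1)b-\omega$. Hardy's inequality shows that $|(\rho-1)b-\omega|/r$ is integrable near infinity. So the difference tends to zero along a sequence of radii. ∎

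**Lemma 3.3.** *Let $c_j\in\mathcal C$ with $k[c_j]\ne0$, $\rho_j\le1$ and $E_0[c_j]\le16\pi$. Suppose that, outside a union of a bounded number of unit balls, $\rho_j\ge\frac12$ and $D\Phi_j$ is bounded in $L^6$. Then, after translations and gauge transformations, a subsequence converges weakly in $H^1_{loc}$ to a configuration $c$ which satisfies the hypotheses of Lemma 3.2 and has $k[c]\neq0$.*

*The assumption on the balls holds whenever $\|D\Phi_j\|_6$ is bounded.*

*Proof.* Along a subsequence, the balls fall into clusters of bounded diameter whose mutual distances tend to infinity. Surround each cluster by a sphere of fixed large radius. By Lemma 3.2, the degrees of $n_j$ on these spheres add up to $k[c_j]$, so one of them is non-zero. Translate that cluster to the origin and apply (R1).

Then $\Phi_j$ is bounded in $H^1_{loc}$, and in $W^{1,6}_{loc}$ outside the cluster. It therefore converges locally uniformly outside the cluster, and the degree passes to the limit. The bounds on $E_0$ and $\|1-\rho\|_6$ pass to the limit too.

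If $\|D\Phi_j\|_6\le C$, then $\rho_j$ is bounded in $C^{0,1/2}$. Since $\|1-\rho_j\|_6\le C$, a bounded number of unit balls covers $\{\rho_j\le\frac12\}$. ∎

*Proof of Theorem 1.4.* Taking $H\equiv1$ and $K=e^{-r/2}$ in (2.1) gives $\mathcal E_\lambda\le4\pi(\frac52+2\ln2)<16\pi$. By (1.4), $\mathcal E_\lambda\ge8\pi$ and minimizers have $|k|=1$.

Let $(A_j,\Phi_j)$ be a minimizing sequence. By (1.3), the charge does not change if we add to $\Phi_j$ a field $\phi$ with $\phi,D\phi\in L^2$. So we may truncate and assume $\rho_j\le1$.

For the same reason we may replace $\Phi_j$ by a minimizer $\Psi_j$ of $\Psi\mapsto E_\lambda[A_j,\Psi]+\|\Psi-\Phi_j\|_2^2$. This exists by the direct method, satisfies $|\Psi_j|\le1$, and does not increase the energy. It solves
$$D_iD_i\Psi_j=\Psi_j-\Phi_j-\tfrac\lambda2(1-|\Psi_j|^2)\Psi_j.$$
The right side is bounded in $L^2$. Thus $\Psi_j\in H^2_{loc}$, and Lemma 3.1 bounds $\|D\Psi_j\|_6$. Lemma 3.3 and lower semicontinuity now give a minimizer. ∎

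Compactly supported variations preserve the charge. So minimizers solve (1.2), and we take them smooth by (R2).

## 4. Minimizers with spherical symmetry

### 4.1 Towards the proof of Theorem 1.3

Two features distinguish our problem from that of [INSZ]. As $\lambda\to0$, the limit has infinite potential energy. As $\lambda\to\infty$, the limit is singular at a point, so several length scales must be controlled together.

We run the uniqueness argument on the linearized equation. This avoids having to put two different minimizers in a common gauge. The statement to be proved is:

> (†) For $\lambda$ small or large, the linearized equation at any minimizer has no solutions other than those generated by translations and gauge transformations.

Section 4.2 makes (†) precise and shows that it forces spherical symmetry. Section 4.3 treats small $\lambda$. Sections 4.4–4.6 treat large $\lambda$, where perturbations are measured in a norm containing the stiff term $\lambda\|\Phi\cdot\phi\|_2^2$.

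### 4.2 The linearized problem

Greek indices run from 1 to 4. Put $\nabla_i=D_i$, $\nabla_4=\Phi\times$, $\mathcal F_{il}=F_{il}$ and $\mathcal F_{i4}=-\mathcal F_{4i}=D_i\Phi$. Then $[\nabla_\mu,\nabla_\nu]=\mathcal F_{\mu\nu}\times$ and $E_0=\frac12\|\mathcal F\|_2^2$.

A perturbation is written $\xi=(\xi_\mu)=(a,\phi)$. Infinitesimal gauge transformations are the fields $\nabla\gamma=(D\gamma,\Phi\times\gamma)$. Let $(\xi\wedge\xi)_{\mu\nu}=\xi_\mu\times\xi_\nu$, and define
$$\|\xi\|_c^2=\int|\nabla\xi|^2,\qquad \mathcal H_c=\{\xi\in L^6:\|\xi\|_c<\infty\},\qquad q^0_c(\xi)=\|\xi\|_c^2+2\int\mathcal F\cdot(\xi\wedge\xi).$$
Expanding and integrating by parts, we obtain
$$\begin{aligned}E_0[c+\xi]={}&E_0[c]+2\int\mathcal F_{\mu\nu}\cdot\nabla_\mu\xi_\nu+q_c^0(\xi)-\|\nabla_\mu\xi_\mu\|_2^2\\&+\int\Big[2\nabla_\mu\xi_\nu\cdot(\xi_\mu\times\xi_\nu)+\tfrac12|\xi\wedge\xi|^2\Big],\end{aligned} \tag{4.1}$$
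$$V(\Phi+\phi)=V(\Phi)-2\theta\,\Phi\cdot\phi-\theta|\phi|^2+\tfrac\lambda4\big(2\Phi\cdot\phi+|\phi|^2\big)^2. \tag{4.2}$$
The second variation, with the gauge-fixing term $\|\nabla_\mu\xi_\mu\|_2^2$ added, is thus
$$q_c(\xi)=q_c^0(\xi)+\int\big[\lambda(\Phi\cdot\phi)^2-\theta|\phi|^2\big].$$
Its operator is
$$(\mathcal L\xi)_\nu=-\nabla_\mu\nabla_\mu\xi_\nu+2\mathcal F_{\mu\nu}\times\xi_\mu+\delta_{\nu4}\big[\lambda(\Phi\cdot\phi)\Phi-\theta\phi\big]. \tag{4.3}$$
Let $\mathcal N(c)$ be the space of smooth solutions of $\mathcal L\xi=0$ with $\xi/(1+r)\in L^2$.

Suppose $\rho\le1$ and $\|1-\rho\|_6\le C$. From $\rho|v\times w|\le|\Phi\times v||w|+|v||\Phi\times w|$ we get
$$\|\xi\wedge\xi\|_2\le C\|1-\rho\|_6\|\xi\|_6^2+C\|\nabla_4\xi\|_3\|\xi\|_6\le C\|\xi\|_6\|\xi\|_c. \tag{4.4}$$

We say that $c_j\to c$ *strongly* if $c_j\rightharpoonup c$ in $H^1_{loc}$ and $\mathcal F_j\to\mathcal F$ in $L^2(\mathbb R^3)$. The second condition follows from the first if $E_0[c_j]\to E_0[c]$.

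Suppose that $c_j\to c$ strongly, with the above bounds on $\rho_j$, and that $\|\xi_j\|_{c_j}\le1$. Then a subsequence of $\xi_j$ converges weakly in $H^1_{loc}$ to some $\xi\in\mathcal H_c$. By (4.4), $\xi_j\wedge\xi_j\rightharpoonup\xi\wedge\xi$ in $L^2$. Therefore
$$\int\mathcal F_j\cdot(\xi_j\wedge\xi_j)\to\int\mathcal F\cdot(\xi\wedge\xi). \tag{4.5}$$

**Lemma 4.1.** *Let $\lambda>0$ and let $c\in\mathcal C$ be a smooth solution of (1.2).*

*(i) Every $\xi\in\mathcal N(c)$ lies in $\mathcal H_c$ and satisfies $q_c(\xi)=0$.*

*(ii) If $\Phi(0)=0$, $D\Phi(0)$ is invertible and $\dim\mathcal N(c)\le4$, then $c$ is spherically symmetric.*

*Proof.* (i) By (1.2), (1.3) and (R2), the divergence and curl of the vector field $(\Phi\cdot B_i)_i\in L^2$ decay exponentially. The Biot–Savart formula gives $\Phi\cdot B=O(r^{-2})$. Hence $|\mathcal F|+\theta\le C(1+r)^{-2}$.

For a standard cutoff $\chi_R$ we have $q_c(\chi_R\xi)=\int|\nabla\chi_R|^2|\xi|^2\to0$. The terms containing $\mathcal F$ and $\theta$ are integrable, and (i) follows.

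(ii) For a Killing field $X$ put $\xi^X_\nu=X_i\mathcal F_{i\nu}$. Then $\xi^X=\mathrm{Lie}_Xc-\nabla(X_iA_i)$. Thus $\xi^X$ and all fields $\nabla\gamma$ solve the linearization of (1.2). A solution of that linearization satisfies $\mathcal L\xi=0$ if $\nabla_\mu\xi_\mu=0$. Also, by (1.2),
$$\nabla_\mu\xi^X_\mu=\partial_lX_i\,F_{il}.$$
By Lax–Milgram, $\nabla_\mu\nabla_\mu\gamma=p$ has a solution with $\gamma\in L^6$ and $\nabla\gamma\in L^2$ whenever $p\in L^{6/5}$. We obtain three kinds of elements of $\mathcal N(c)$.

*Translations.* For constant $X$ we have $\xi^X\in\mathcal N(c)$. Its component $\phi(0)$ equals $X_iD_i\Phi(0)$.

*A gauge mode.* Since $\nabla_\mu\nabla_\mu\Phi=-\theta\Phi\in L^{6/5}$, there is $\gamma_*\in\Phi+L^6$ with $\nabla\gamma_*\in\mathcal N(c)$. This mode has $\phi(0)=0$. It is non-zero: otherwise $|\gamma_*|\equiv1$ and $\Phi\times\gamma_*\equiv0$, which contradicts the invertibility of $D\Phi(0)$.

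*Rotations.* For $X=z\times x$ we have $\nabla_\mu\xi_\mu^X=2z_iB_i$. Solve $-\Delta w=2z_i\,\Phi\cdot B_i$ with $\nabla^2w\in L^2$ and $\nabla w\in L^6$. By (R2), $\nabla_\mu\nabla_\mu(w\Phi)+2z_iB_i\in L^{6/5}$. Correcting $w\Phi$ by Lax–Milgram gives a smooth $\gamma$ with $\xi^X+\nabla\gamma\in\mathcal N(c)$. This element also has $\phi(0)=0$.

The first two kinds span a space of dimension four, hence all of $\mathcal N(c)$. So each rotation mode is a combination of them. Evaluating $\phi(0)$ shows that no translation occurs in the combination. Hence $\xi^X$, and with it $\mathrm{Lie}_Xc$, is an infinitesimal gauge transformation. ∎

The precise form of (†) is therefore $\dim\mathcal N(c)\le4$.

### 4.3 Small coupling

Let $c_0$ be given by (1.6) with $K_0=r/\sinh r$ and $H_0=\coth r-1/r$. We use the following known facts.

**(R3)** Every solution of $B=D\Phi$ with $E_0=8\pi$ and $\rho\to1$ at infinity equals $c_0$ up to translation and gauge ([Hi, Do], with the asymptotics of [JT]). The form $q^0_{c_0}$ is non-negative on $\mathcal H_{c_0}$ and its null space $\mathcal N_0$ has dimension four [Ta]. It is spanned by the translation modes and by $(D\Phi_0,0)$.

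Cutting off $1-H_0$ at radius $R$ gives $\mathcal E_\lambda\le8\pi+C/R+C\lambda R$. Hence $\mathcal E_\lambda\to8\pi$ as $\lambda\to0$.

Testing (1.2) with $\Phi$ gives $\int\theta\rho^2=\int|D\Phi|^2$. Since $\theta=\theta\rho^2+2V$, a minimizer has $\|\theta\|_1\le32\pi$. As $0\le\theta\le\lambda/2$,
$$\int\theta|\phi|^2\le\|\theta\|_{3/2}\|\phi\|_6^2\le C\lambda^{1/3}\|\xi\|_c^2. \tag{4.6}$$

We also note a consequence of (4.5). Suppose $c_j\to c_0$ strongly, $\|\xi_j\|_{c_j}=1$ and $\limsup q^0_{c_j}(\xi_j)\le0$. Then a weak limit $\xi$ satisfies $1+2\int\mathcal F\cdot(\xi\wedge\xi)\le0$ and $\|\xi\|_{c_0}\le1$. By (R3),
$$\xi\in\mathcal N_0\setminus\{0\}. \tag{4.7}$$

**Proposition 4.2.** *Let $c_j$ be minimizers with $\lambda_j\to0$. Along a subsequence, $\Phi_j$ has a zero at which $D\Phi_j$ is invertible, and $\dim\mathcal N(c_j)\le4$.*

*Proof.* By (3.1) and Lemma 3.3, we may assume $c_j\rightharpoonup c$ with $k[c]\ne0$ and $E_0[c]\le8\pi$. By (1.4) and (R3), we may take $c=c_0$ after conjugation and translation. The convergence is then strong.

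By (R1) with $p=6$, we may also assume that $A_j$ is bounded in $W^{1,6}_{loc}$. Then (1.2) bounds $\Phi_j$ in $W^{2,6}_{loc}$, so $\Phi_j$ converges in $C^1_{loc}$. The limit has a nondegenerate zero, hence so does $\Phi_j$.

Suppose $\dim\mathcal N(c_j)\ge5$ along a subsequence. Choose $\xi_j\in\mathcal N(c_j)$ with $\|\xi_j\|_{c_j}=1$, orthogonal to $\mathcal N_0$ in $L^2(\mathbb B_1)$. Lemma 4.1(i) and (4.6) give $q^0_{c_j}(\xi_j)\le C\lambda_j^{1/3}$. By (4.7), the limit is a non-zero element of $\mathcal N_0$ which vanishes on $\mathbb B_1$. This is impossible, since the four modes are independent on $\mathbb B_1$. ∎

**Proposition 4.3.** *For small $\lambda$ there is at most one minimizer of the form (1.6) with $H>0$.*

*Proof.* Suppose $c_j\ne\tilde c_j$ are two such minimizers, with $\lambda_j\to0$. By (2.1), both sequences are bounded in $H^1_{loc}$, and $1-H_j,\ 1-\tilde H_j\le Cr^{-1/2}$. Their weak limits have the form (1.6), charge one and energy at most $8\pi$. So both limits equal $c_0$.

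The energies converge. Hence $K_j'\to K_0'$ and $rH_j'\to rH_0'$ in $L^2(dr)$, and likewise for $\tilde c_j$. By the Sobolev and Hardy inequalities, $\xi_j=\tilde c_j-c_j$ tends to zero in $L^6$.

The fields $\xi_j$ decay exponentially and are odd in $x$. The field $\nabla_\mu\xi_{j,\mu}$ is even and is a radial multiple of $\hat x$, so it vanishes. Now use $E_{\lambda_j}[\tilde c_j]=E_{\lambda_j}[c_j]$ and the criticality of $c_j$ in (4.1) and (4.2). With (4.4) and (4.6), we obtain
$$q^0_{c_j}(\xi_j)\le C\big(\|\xi_j\|_6+\lambda_j^{1/3}\big)\|\xi_j\|_{c_j}^2.$$
By (4.7), the normalized differences converge to a non-zero odd element of $\mathcal N_0$. But all elements of $\mathcal N_0$ are even. ∎

### 4.4 The limit problem at infinite coupling

Let $K$ minimize (2.1) with $H\equiv1$ and $K(0)=1$. Call the resulting configuration $c_*=(A_*,\hat x)$ and its energy $E_*$; see [BM]. Since $c_*\in\mathcal C$, we have $\mathcal E_\lambda\le E_*$ for every $\lambda$.

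We may take $0\le K\le1$. Put $\beta=(1-K^2)/r^2$. Then $K''=K(1-\beta)$, so $0<K<1$ on $(0,\infty)$. The function $u=-K'/K$ solves
$$u'=u^2-1+\beta.$$
We need three properties of $u$.

- *$u<1$.* Otherwise $u$ would blow up at a finite radius.
- *$u>0$.* If $K'>0$ somewhere, there is a local minimum $r_1$ and a higher local maximum $r_2>r_1$. The equation gives $\beta(r_1)\le1\le\beta(r_2)$, whereas the definition gives $\beta(r_1)>\beta(r_2)$. So $K'\le0$. At a zero of $K'$ we would then have $K''=0$ and $K'''=2K/r>0$, which is impossible.
- *$u(0+)=0$.* The function $y=1-K$ solves $-y''+K(1+K)r^{-2}y=K$. Comparison near $0$ gives $y\le Cr^{3/2}$. So $\beta$ is integrable and $K'(0)=0$.

Define
$$g(r)=\int_r^\infty\beta,\qquad h=g+u.$$
Then $h'=u^2-1<0$ and $h(0)=g(0)$. As $h$ is positive and decreasing, $u$ and $h$ tend to $1$ at infinity. In particular, $K$ decays exponentially.

Now let $c=(A,n)\in\mathcal C$ with $|n|=1$. Write $B_i=b_in+B_i^\perp$ and $\sigma=W_i\cdot B_i$. By (1.3), $\operatorname{div}b=\sigma$. In a positive orthonormal frame $(\hat x,\tau_1,\tau_2)$ put
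$$\eta=B^\perp-uW,\qquad Z=(W_r,\ W_{\tau_2}-n\times W_{\tau_1}),\qquad\text{so that}\quad|Z|^2=|W|^2-2\omega\cdot\hat x.$$

Suppose that $n$ is continuous away from the origin. Let $m(r)=\int_{\mathbb B_r}\sigma$ be the flux of $b$ through $\mathbb S_r$. By (3.2), the flux of $\omega$ is $4\pi k-m$. Hence
$$\int\big[\beta\,b\cdot\hat x+(1-u^2)\,\omega\cdot\hat x+u\sigma\big]dx=\int_0^\infty\big[(um)'-4\pi k\,h'\big]dr=4\pi k\,h(0).$$
Completing squares gives
$$E_0[c]=8\pi k\,h(0)-\int\beta^2dx+\int\big[|b-\beta\hat x|^2+|\eta|^2+(1-u^2)|Z|^2\big]dx. \tag{4.8}$$
The last integral vanishes for $c_*$, so $E_*=8\pi h(0)-\int\beta^2dx$. This identity combines Bogomol'nyi's argument with the Jacobian calibration of Brezis, Coron and Lieb [BCL].

**Lemma 4.4.** *Let $c=(A,n)\in\mathcal C$ with $|n|=1$, $n$ continuous outside a ball, $B\in H^1_{loc}$, $k[c]>0$ and $E_0[c]\le E_*$. Then $E_0[c]=E_*$. After a translation, $c$ is gauge equivalent to $c_*$ on $\mathbb R^3\setminus\{0\}$.*

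*Proof.* By Lemma B.1, we can choose the origin so that
$$\int\big[\beta|b|+(1-u^2)|\omega|+u|\sigma|\big]\ge4\pi h(0).$$
Since $2|\omega|\le|W|^2$ and $|\sigma|\le|W||B^\perp|$, it follows that
$$E_0[c]\ge E_*+\int\big(|B^\perp|-u|W|\big)^2.$$
Hence $u|W|=|B^\perp|\in L^6_{loc}$, and $n$ is continuous away from the origin. Now (4.8) applies and gives $k=1$, $b=\beta\hat x$, $\eta=0$ and $Z=0$.

From $\operatorname{div}b=u|W|^2$ we get $|W|^2=2K^2/r^2$. So there is a map $G$ into $SO(3)$ with $G\hat x=n$ and $G(K\partial_i\hat x)=W_i$. It is locally $H^1$ away from the origin, because $W=B^\perp/u$.

In this gauge, $n$, $W$ and $B$ agree with those of $c_*$. Thus $A=A_*+\alpha\hat x$ for a real 1-form $\alpha$. The second identity in (1.3) gives $\alpha\wedge W=0$. As $W$ has rank two, $\alpha=0$. ∎

From now on $n$ and $W$ refer to $c_*$. On $\mathcal T=\{\xi\in\mathcal H_{c_*}:n\cdot\phi=0\}$ define
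$$q_*(\xi)=q^0_{c_*}(\xi)-\int|W|^2|\phi|^2.$$

**Lemma 4.5.** *The form $q_*$ is non-negative on $\mathcal T$, and its null space has dimension at most one.*

*Proof.* First let $\xi\in\mathcal T$ be smooth with compact support in $\mathbb R^3\setminus\{0\}$. Apply (4.8) to $\big(A_*+ta,\frac{n+t\phi}{|n+t\phi|}\big)$ and compare the terms of order $t^2$ with (4.1). Denoting $t$-derivatives at $0$ by dots, we find
$$q_*(\xi)=\|\nabla_\mu\xi_\mu\|_2^2+\int\big[|\dot b|^2+|\dot\eta|^2+(1-u^2)|\dot Z|^2\big].$$
By Hardy's inequality and (4.4), such fields are dense in $\mathcal T$ and $q_*$ is continuous. So $q_*\ge0$, and a null vector satisfies $\nabla_\mu\xi_\mu=0$ and $\dot b=\dot\eta=\dot Z=0$. The last three conditions are unchanged when a field $\nabla\gamma$ is added to $\xi$.

We claim that a null vector is of the form $\nabla\gamma$ on $\mathbb R^3\setminus\{0\}$. Subtracting $\nabla(\phi\times n)$, we may assume $\phi=0$. Then $\dot W_i=a_i\times n$. Linearizing $\operatorname{div}b=u|W|^2+W\cdot\eta$ gives $W\cdot\dot W=0$. Together with $\dot Z=0$, this yields $\dot W=\tau\,n\times W$ for a scalar function $\tau$. Adding $\nabla(\tau n)$, we reach $\dot W=0$, that is, $a=\alpha n$. The linearization of (1.3) now gives $\alpha\wedge W=0$, so $\alpha=0$. The claim follows.

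Thus a null vector is $\xi=\nabla\gamma$ with $\nabla_\mu\nabla_\mu\gamma=0$, and $|\gamma|$ is subharmonic away from the origin. Since $D\gamma\in L^6$, the function $|\gamma|$ is bounded near $0$ and is $O(r^{1/2})$ at infinity. Also $|n\times\gamma|=|\nabla_4\phi|\in L^2$.

We have $\Delta(n\cdot\gamma)=2W\cdot D\gamma-|W|^2\,n\cdot\gamma$, which lies in $L^1\cap L^2$ outside $\mathbb B_1$. So the sublinear function $n\cdot\gamma$ has a limit at infinity. If this limit is zero, the averages of $|\gamma|$ over large balls tend to zero, and $\gamma=0$. Hence $\gamma$ is determined by one real number. ∎

### 4.5 The core and the neck

In this subsection and the next, $c_j$ are minimizers with $\lambda_j\to\infty$, and $\varepsilon_j=\lambda_j^{-1/2}$. We pass to subsequences without comment. As in Appendix A, we write
$$e=|D\Phi|^2+V,\qquad \Theta(x,r)=\frac1r\int_{\mathbb B_r(x)}e.$$

**Lemma 4.6.** *After conjugation, translations and gauge transformations, the following hold.*

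*(i) The sequence $c_j$ converges strongly to $c_*$, written in a suitable gauge, and $\int V_j\to0$. Moreover $A_j$ is bounded in $W^{1,6}_{loc}$ and $\Phi_j(0)=0$.*

*(ii) On $\{r\ge s\}$, for each $s>0$, we have $\rho_j\to1$ uniformly and $\theta_j\rightharpoonup|W|^2$ weakly-$*$ in $L^\infty$. Also $\lim_{R\to\infty}\limsup_j\sup_{r\ge R}\theta_j=0$.*

*Proof.* Let $r_*$ and $\eta_0$ be as in Lemma A.1. A bounded number of unit balls covers $\{x:\Theta_j(x,r_*)>\eta_0\}$. Outside these balls $e_j\le C$, so $\rho_j\to1$ there and Lemma 3.3 applies. By (3.1), we may use (R1) with $p=6$.

After conjugation, the limit satisfies the hypotheses of Lemma 4.4, because $\mathcal E_{\lambda_j}\le E_*$. So it is $c_*$ and the energies converge. This gives strong convergence, $\int V_j\to0$, and $e_j\to|W|^2$ in $L^1$.

Since $W$ is bounded away from the origin, Lemma A.1 bounds $e_j$, $B_j$ and $\theta_j$ on $\{r\geq s\}$, and $\rho_j\to1$ there. As the charge is non-zero, $\Phi_j$ has a zero. This zero tends to the origin, and we translate it there.

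The identity $\theta_j\rho_j^2=|D\Phi_j|^2-\frac12\Delta\rho_j^2$ identifies the weak limit of $\theta_j$. Finally, (A.2) gives $-\Delta e_j\le Ce_j$ on $\{r\ge1\}$. The mean value inequality makes $e_j$ uniformly small near infinity, and Lemma A.1(iii) does the same for $\theta_j$. ∎

Write $\Theta_j(r)=\Theta_j(0,r)$. Since $|W|^2\le2/r^2$, the monotonicity formula (A.1) gives
$$\limsup_j\ \sup_{s\le r}\Theta_j(s)\le8\pi+Cr. \tag{4.9}$$

After rescaling by a factor tending to zero, $A_j$ tends to zero in $W^{1,6}_{loc}$. Hence (1.2) gives $W^{2,6}$ bounds, and so $C^1$ compactness, for the rescaled $\Phi_j$ wherever the rescaled $\theta_j$ is bounded.

For the core we use the theorem of Millot and Pisante.

**(R4)** ([MP]) Let $U:\mathbb R^3\to\mathbb R^3$ be a non-constant local minimizer of $\int|\nabla U|^2+\frac14(1-|U|^2)^2$ whose energy in $\mathbb B_R$ is $O(R)$. Then $U(y)=f(|y|)\hat y$ up to a translation and an orthogonal map. The profile $f$ increases from $0$ to $1$, and $f'(0)>0$.

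The maps $U_j(y)=\Phi_j(\varepsilon_jy)$ converge in $C^1_{loc}$ to a local minimizer $U$ with $U(0)=0$. By (4.9) its energy grows at most linearly, so $U\not\equiv0$. Therefore
$$U_j\to f(|y|)\,O\hat y\quad\text{in }C^1_{loc},\quad\text{for some }O\in O(3). \tag{4.10}$$
In particular, $D\Phi_j(0)$ is invertible for large $j$.

**Lemma 4.7.** *There are $L,r_0>0$ such that, for all large $j$ and all $r\in[L\varepsilon_j,r_0]$, we have $r^2\theta_j\le\frac{33}{16}$ on $\mathbb S_r$ and*
$$\int_{\mathbb S_r}\big[|D_\tau\phi|^2+\lambda_j(\Phi_j\cdot\phi)^2\big]\ge\frac{31}{16\,r^2}\int_{\mathbb S_r}|\phi|^2\qquad\text{for all }\phi\in H^1(\mathbb S_r,\mathbb R^3).$$
*Here $D_\tau$ is the tangential covariant derivative.*

*Proof.* Call a sequence of radii *intermediate* if $r_j\to0$ and $r_j/\varepsilon_j\to\infty$. It suffices to prove both assertions at $r=r_j$ along a subsequence of any intermediate sequence. Put $v_j(y)=\Phi_j(r_jy)$.

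*Step 1: the possible limits.* By (4.10), $\liminf_{L\to\infty}\lim_j\Theta_j(L\varepsilon_j)\ge8\pi$. With (4.9) and (A.1), this gives $\Theta_j(tr_j)\to8\pi$ for every $t>0$. Using (A.1) again, $\partial_rv_j\to0$ in $L^2$ on annuli. Hence $v_j\rightharpoonup v(\hat y)$ in $H^1_{loc}$, with $|v|=1$ and $\int_{\mathbb S^2}|\nabla v|^2\le8\pi$.

Passing to the limit in $D_i(\Phi_j\times D_i\Phi_j)=0$ shows that $v:\mathbb S^2\to\mathbb S^2$ is weakly harmonic. So it is smooth [He], and conformal or anticonformal. Thus $v$ is either constant or a Möbius map of energy $8\pi$.

In the second case no energy is lost. So $v_j$ converges strongly in $H^1_{loc}$ and the potential energy tends to zero. The stress tensor of Appendix A then has a divergence-free limit on $\mathbb R^3$, which gives $\int_{\mathbb S^2}\hat y\,|\nabla v|^2=0$. A Möbius map with this property is an orthogonal map, as in [BCL].

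*Step 2: the limit is not constant.* Let $\mu_j(r)$ be the norm of the mean of $\Phi_j$ over $\mathbb S_r$. By Step 1, its only limit values along intermediate sequences are $1$ (constant limit) and $0$ (orthogonal limit). By (4.10), $\mu_j(L_j\varepsilon_j)\to0$ if $L_j\to\infty$ slowly enough. If $\mu_j(r_j)\to1$, continuity would give an intermediate sequence with $\mu_j=\frac12$. So $v$ is an orthogonal map.

*Step 3: conclusion.* By strong convergence, Lemma A.1(ii) bounds $r_j^2e_j$ on an annulus around $\mathbb S_{r_j}$. Then Lemma A.1(iii) bounds $r_j^2\theta_j$ there. Hence $v_j\to v$ in $C^1$ near $\mathbb S^2$. A second use of Lemma A.1(iii), on balls of radius $\delta r_j$ with $\delta$ small, gives $\limsup_j\sup_{\mathbb S_{r_j}}r_j^2\theta_j\le2$.

Suppose the second assertion fails. Normalize $\phi$ in $L^2(\mathbb S^2)$ and pass to the limit, using $\lambda_jr_j^2\to\infty$. After an orthogonal map, we obtain a tangent vector field $\phi$ on $\mathbb S^2$ with $\int|\nabla\phi|^2<2\int|\phi|^2$. But for tangent fields
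$$\int|\nabla\phi|^2=\int\big[(\operatorname{div}\phi)^2+(\operatorname{curl}\phi)^2\big]\ge2\int|\phi|^2,$$
a contradiction. ∎

### 4.6 The linearized problem for large coupling

The next proof linearizes the monotone quantity used in [Mi, MP].

**Lemma 4.8.** *Let $U=f(r)\hat x$ be as in (R4), and let $\psi$ solve*
$$-\Delta\psi+(U\cdot\psi)U-\tfrac12(1-f^2)\psi=0\quad\text{in }\mathbb R^3.$$
*If $\psi(0)=0$, $\psi\in L^6$ and $\nabla\psi,\ U\cdot\psi\in L^2$, then $\psi=0$.*

*Proof.* The field $\zeta=\psi/f$ solves
$$\Delta\zeta+2\frac{f'}f\,\zeta_r+\frac2{r^2}\,\zeta=f^2(\hat x\cdot\zeta)\hat x.$$
View $\zeta(r,\cdot)$ as a map on $\mathbb S^2$ and set
$$\mathcal M(r)=\int_{\mathbb S^2}\big[r^2|\zeta_r|^2-|\nabla_{\mathbb S^2}\zeta|^2+2|\zeta|^2-r^2f^2(\hat x\cdot\zeta)^2\big].$$
Multiplying the equation by $2r^2\zeta_r$ gives
$$\mathcal M'=-\int_{\mathbb S^2}\Big[\Big(2r+4r^2\frac{f'}f\Big)|\zeta_r|^2+(r^2f^2)'(\hat x\cdot\zeta)^2\Big]\le0.$$
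As $r\to0$, $\zeta$ tends in $C^1(\mathbb S^2)$ to a linear function of $\hat x$, and $r\zeta_r\to0$. So $\mathcal M(0+)=0$. The negative part of $\mathcal M$ is integrable on $(1,\infty)$ by hypothesis. Hence $\mathcal M\equiv0$ and $\zeta_r\equiv0$. Since $\psi\in L^6$, we get $\zeta=0$. ∎

**Proposition 4.9.** *For large $j$, $\dim\mathcal N(c_j)\le4$.*

*Proof.* By Lemma 4.5 there is a functional $\ell(\xi)=\int\xi\cdot\chi$, with $\chi$ smooth and compactly supported, which is injective on the null space of $q_*$. Suppose $\dim\mathcal N(c_j)\ge5$ along a subsequence. Then we can choose $\xi_j=(a_j,\phi_j)\in\mathcal N(c_j)$ with
$$\phi_j(0)=0,\qquad \ell(\xi_j)=0,\qquad \int\mathcal D_j=1,\quad\text{where }\mathcal D_j=|\nabla\xi_j|^2+\lambda_j(\Phi_j\cdot\phi_j)^2.$$
We may assume $\xi_j\rightharpoonup\xi$. Then $\xi\in\mathcal T$, $\|\xi\|_{c_*}\le1$ and $\ell(\xi)=0$. By Lemma 4.1(i),
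$$1=-2\int\mathcal F_j\cdot(\xi_j\wedge\xi_j)+\int\theta_j|\phi_j|^2. \tag{4.11}$$
The first integral converges by (4.5). We split the second into three regions.

*Step 1: the core.* Put $\psi_j(y)=\varepsilon_j^{1/2}\phi_j(\varepsilon_jy)$. The norms $\|D\psi_j\|_2$, $\|\psi_j\|_6$ and $\|U_j\cdot\psi_j\|_2$ are bounded. Rescale the fourth component of (4.3). The only term containing $a_j$ is $2D_i\Phi_j\times a_{j,i}$, and after rescaling it is $O(\varepsilon_j)$ in $L^6_{loc}$.

So $\psi_j$ is bounded in $W^{2,2}_{loc}$ and converges locally uniformly. Up to the orthogonal map in (4.10), the limit satisfies the hypotheses of Lemma 4.8. It is therefore zero, and
$$\int_{\mathbb B_{L\varepsilon_j}}\theta_j|\phi_j|^2\le\frac12\int_{\mathbb B_L}|\psi_j|^2\to0.$$

*Step 2: the neck.* Fix $s\le r_0$. Hardy's inequality on a ball reads
$$\int_{\mathbb B_s}|D_r\phi_j|^2\ge\frac14\int_{\mathbb B_s}\frac{|\phi_j|^2}{r^2}-\frac1{2s}\int_{\mathbb S_s}|\phi_j|^2.$$
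Adding the inequality of Lemma 4.7 gives
$$\int_{\mathbb B_s}\mathcal D_j\ge\frac{35}{16}\int_{\mathbb B_s\setminus\mathbb B_{L\varepsilon_j}}\frac{|\phi_j|^2}{r^2}-\frac1{2s}\int_{\mathbb S_s}|\phi_j|^2.$$
Now use $r^2\theta_j\le\frac{33}{16}$, Step 1, and lower semicontinuity outside $\mathbb B_s$. We get
$$\limsup_j\int_{\mathbb B_s}\theta_j|\phi_j|^2\le\frac{33}{35}\Big(1-\int_{r>s}|\nabla\xi|^2\Big)+\frac1{2s}\int_{\mathbb S_s}|\phi|^2.$$

*Step 3: the exterior.* Since $\rho_j^2|\phi_j|^2\le\mathcal D_j$, the fields $\phi_j$ are bounded in $L^2(\{r>s\})$. Lemma 4.6(ii) gives
$$\int_{r>s}\theta_j|\phi_j|^2\to\int_{r>s}|W|^2|\phi|^2.$$

Insert these limits in (4.11). As $\phi/r\in L^2$, we can let $s\to0$ along a sequence for which the boundary term tends to zero. The result is
$$q_*(\xi)+\frac2{35}\big(1-\|\xi\|_{c_*}^2\big)\le0.$$
By Lemma 4.5, $\xi$ is a null vector of $q_*$ of norm one. This contradicts $\ell(\xi)=0$. ∎

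### 4.7 Proof of Theorem 1.3

Take any sequence of minimizers with $\lambda_j\to0$ or $\lambda_j\to\infty$. Along a subsequence, $\Phi_j$ has a nondegenerate zero and $\dim\mathcal N(c_j)\le4$. This is Proposition 4.2 in the first case, and (4.10) with Proposition 4.9 in the second.

Translate the zero to the origin. Lemma 4.1(ii) and Proposition 1.2 show that $c_j$ has the form (1.6). As the sequence was arbitrary, every minimizer has this form once $\lambda$ is small enough or large enough.

By Lemma 2.1, $K>0$ and $H$ has one sign. The minimizer with $H>0$ is unique, by Proposition 4.3 for small $\lambda$ and by Lemma 2.1 for $\lambda>4$. It exists by Theorem 1.4. Its conjugate is the only minimizer with $H<0$. The two are inequivalent, since their charges differ. ∎

## Appendix A. Monotonicity and small energy regularity

We adapt the arguments of Schoen [Sc], Chen and Struwe [CS], and Bethuel, Brezis and Hélein [BBH]. Recall that $e=|D\Phi|^2+V$ and $\Theta(x,r)=r^{-1}\int_{\mathbb B_r(x)}e$.

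**Lemma A.1.** *There are universal constants $C,\eta_0,r_*>0$ such that every smooth solution of (1.2) with $\lambda>0$ and $E_\lambda\le16\pi$ has the following properties.*

*(i) We have*
$$\partial_r\Theta(x,r)\ge\frac2r\int_{\mathbb S_r(x)}|D_r\Phi|^2-C, \tag{A.1}$$
$$-\Delta e\le C(1+e+|B|)\,e. \tag{A.2}$$

*(ii) If $r\le r_*$ and $\Theta(x,r)\le\eta_0$, then $e+|B|^2\le64r^{-2}$ on $\mathbb B_{r/4}(x)$.*

*(iii) If $s\sqrt\lambda\ge6$ and $\rho^2\ge\kappa\ge\frac12$ on $\mathbb B_s(x)$, then*
$$\theta(x)\le\kappa^{-1}\sup_{\mathbb B_s(x)}|D\Phi|^2+\lambda\exp\big(-s\sqrt\lambda/4\big).$$

*Proof.* (i) The stress tensor $T_{il}=e\,\delta_{il}-2D_i\Phi\cdot D_l\Phi$ satisfies $\partial_iT_{il}=2D_i\Phi\cdot(F_{li}\times\Phi)$. Testing with the position vector gives
$$\partial_r\Theta=\frac2r\int_{\mathbb S_r}|D_r\Phi|^2+\frac2{r^2}\int_{\mathbb B_r}V+O\Big(\frac1r\int_{\mathbb B_r}|B||D\Phi|\Big).$$
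By (3.1), $\int_{\mathbb B_r}|B|^2\le Cr^2$. This proves (A.1).

The second equation in (1.2) implies
$$-\lambda^{-1}\Delta\theta+\rho^2\theta=|D\Phi|^2. \tag{A.3}$$
Commuting derivatives in (1.2) gives
$$\tfrac12\Delta|D\Phi|^2\ge-\theta|D\Phi|^2-C(1+|B|)|D\Phi|^2.$$
Since $V=\theta^2/\lambda$, (A.3) gives $\frac12\Delta V\ge\rho^2\theta^2-\theta|D\Phi|^2$. Where $\rho\ge\frac12$, we have $\rho^2\theta^2-2\theta|D\Phi|^2\ge-4|D\Phi|^4$. Where $\rho\le\frac12$, we have $\theta\le CV$. This proves (A.2).

(ii) Taking the curl of the first equation in (1.2) gives
$$-\Delta|B|^2\le C\big(|B|^3+|B||D\Phi|^2+|B|^2\big).$$
So $w=1+e+|B|^2$ satisfies $-\Delta w\le Cw^2$. By (A.1) and (3.1),
$$s^{-1}\int_{\mathbb B_s(y)}w\le C(\eta_0+r_*)\qquad\text{whenever }\mathbb B_s(y)\subset\mathbb B_{r/2}(x).$$
Let $y$ maximize $d^2w$ on $\mathbb B_{r/2}(x)$, where $d$ is the distance to the boundary. Suppose the maximum exceeds $4$, and put $s=w(y)^{-1/2}$. Then $s<d(y)/2$, and on $\mathbb B_s(y)$ we have $w\le4w(y)$ and $-\Delta w\le Cs^{-2}w$. The mean value inequality gives $1=s^2w(y)\le C(\eta_0+r_*)$. This is false for small $\eta_0$ and $r_*$. So $d^2w\le4$, which proves (ii).

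(iii) The function
$$y\mapsto\kappa^{-1}\sup_{\mathbb B_s(x)}|D\Phi|^2+\lambda\exp\Big(\frac{\sqrt\lambda\,(|y-x|^2-s^2)}{4s}\Big)$$
is a supersolution of (A.3) on $\mathbb B_s(x)$. It dominates $\theta\le\lambda/2$ on the boundary. ∎

## Appendix B. The choice of a centre

We use the notation of Section 4.4. The proof relies on the uncrossing of cuts, a device from the theory of network flows [GH, PR].

**Lemma B.1.** *Let $(A,n)\in\mathcal C$ with $|n|=1$, $n$ continuous outside a ball, and $k\ne0$. For $x_0\in\mathbb R^3$ put*
$$I(x_0)=\int\big[\beta|b|+(1-u^2)|\omega|+u|\sigma|\big]dx,$$
*where $\beta$ and $u$ are evaluated at $|x-x_0|$. Then $I(x_0)\ge4\pi h(0)$ for some $x_0$.*

*Proof.* *Step 1: reduction.* Mollify $A$, and mollify $n$ outside a ball. Inside the ball, maps that are smooth away from finitely many points are dense among $\mathbb S^2$-valued $H^1$ maps with a given smooth trace [BZ]. We obtain approximations of the same charge whose singular points lie in a fixed ball and whose fields $B$ and $W$ converge in $L^2(\mathbb R^3)$.

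The functional $I$ is continuous in $x_0$ and converges uniformly along the approximation. So it suffices to take $A$ smooth and $n$ smooth away from points $x_1,\dots,x_N$, and to show that $I(x_i)\ge4\pi h(0)$ for some $i$. The degrees of these points add up to $k$.

*Step 2: cuts.* Consider pairs $S=(\Omega,\Omega')$ of bounded Boolean combinations of balls, with no $x_i$ on the spheres involved. Define
$$\operatorname{cap}(S)=\int_{\partial\Omega}|\omega|+\int_{\partial\Omega'}|b|+\int_{\Omega\triangle\Omega'}|\sigma|.$$
Let $d(\Omega)$ be the total degree in $\Omega$. The flux of $b$ through $\partial\Omega'$ is $\int_{\Omega'}\sigma$. The flux of $\omega$ through $\partial\Omega$ is $4\pi d(\Omega)-\int_\Omega\sigma$. Therefore
$$4\pi|d(\Omega)|\le\operatorname{cap}(S). \tag{B.1}$$
Take set differences componentwise. The functions $1_{S\setminus T}$ and $1_{T\setminus S}$ are the positive and negative parts of $1_S-1_T$. Hence
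$$\operatorname{cap}(S\setminus T)+\operatorname{cap}(T\setminus S)\le\operatorname{cap}(S)+\operatorname{cap}(T). \tag{B.2}$$

*Step 3: conclusion.* For $0<t<h(0)$ let
$$S_{i,t}=\big(\{h(|x-x_i|)>t\},\ \{g(|x-x_i|)>t\}\big).$$
For $t<1$ the first set is $\mathbb R^3$, and the same formula gives $\operatorname{cap}(S_{i,t})\ge|\int\sigma|=4\pi|k|$. For $t>1$ both sets are balls around $x_i$. Since $|h'|=1-u^2$, $|g'|=\beta$ and $h-g=u$, the coarea formula gives
$$I(x_i)=\int_0^{h(0)}\operatorname{cap}(S_{i,t})\,dt.$$

Suppose $I(x_i)<4\pi h(0)$ for all $i$. Then for each $i$ there is a pair of balls centred at $x_i$ with $\operatorname{cap}<4\pi$. Work in the finite Boolean ring generated by these balls. Among families of $N$ pairs with $\operatorname{cap}<4\pi$ whose first components cover all the $x_i$, choose one whose first components have least total volume.

If two first components overlapped, (B.2) would let us replace one of the two pairs by its difference with the other. This keeps the covering and lowers the volume. So the first components are disjoint. By (B.1), each has total degree zero. Hence $k=0$, a contradiction. ∎
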